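\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fE}{\mathfrak E}
\newcommand{\bd}{\mathbf d}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
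\let\Im\relax\DeclareMathOperator{\Im}{Im}

\begin{document}

\title[Quadratic quasilinear Schr\"odinger equations]{Global solutions of quadratic quasilinear Schr\"odinger equations with variable coefficients and obstacles in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence and scattering for quasilinear Schr\"odinger equations with \emph{quadratic} nonlinearity in $(3+1)$ dimensions. The linear part may contain a large stationary short-range metric, magnetic and electric potentials, and a Dirichlet obstacle. Its global behavior enters only through a polynomial resolvent bound, so unstable trapping is allowed. The nonlinearity needs an energy structure, and the only further restriction on its quadratic part is that the coefficient of $|u|^2$ decay at infinity. For these operators this answers a question of Oh, Pasqualotto and Tang, who treated cubic nonlinearities. The solutions decay like $t^{-1}$, and we show that this rate is optimal. The proof uses neither normal forms nor the distorted Fourier transform. Nonlinear cancellations are read off from the sign of the \emph{time frequency}, which does not depend on the geometry.
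\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cK\subset\R^3$ be a compact set with smooth boundary, possibly empty, and put $\cM=\R^3\setminus\cK$. Given an elliptic operator
\begin{equation}\label{eq:H}
\cH u=-\p_j(a^{jk}\p_ku)-ib^j\p_ju-i\p_j(b^ju)+cu
\end{equation}
on $\cM$, we study the problem
\begin{equation}\label{eq:main}
\begin{cases}
(i\p_t-\cH)u=\cN(u)&\text{in }[0,\infty)\times\cM,\\
u(0)=u_0&\text{on }\cM,\\
u=0&\text{on }[0,\infty)\times\p\cK,
\end{cases}
\end{equation}
where $\cN(u)=\cN(x,u,\nabla u,\nabla^2u)$.

Our goal is to show that small localized data lead to global solutions when $\cN$ is quadratic. Oh, Pasqualotto and Tang \cite{OPT} recently proved this for cubic phase-invariant $\cN$, allowing large coefficients, obstacles and unstable trapping. They left the quadratic case as an open question. In three dimensions the power $2$ is the Strauss exponent. Dispersive estimates no longer suffice at this power, and one has to use cancellations that depend on the monomial. For $\cH\ne-\Delta$, the published results we know of concern potential perturbations and the semilinear terms $u^2$ and $\bar u^2$ \cite{GHW,Leg20,Leg21,PS}.

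A model case of our theorem is the equation
\begin{equation}\label{eq:model}
(i\p_t+\Delta)u=\alpha_1u^2+\alpha_2\bar u^2+\tfrac12|\nabla u|^2-\Div(\Re u\,\nabla u),\qquad \alpha_1,\alpha_2\in\mathbb C,
\end{equation}
outside two disjoint strictly convex obstacles. Here one ray is trapped, and the equation is quadratic, quasilinear and not phase invariant.

The proof has three ingredients.
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item \emph{Dyadic decomposition in time frequency.} It commutes with $\cH$ and with the boundary condition, and it interacts with products in the usual way.
\item \emph{The sign of the time frequency.} Since $\cH\ge0$, only positive time frequencies propagate. Two of them cannot add up to a smaller one, and this is the cancellation in $u^2$ and $\bar u^2$.
\item \emph{Pointwise decay from scaling and rotations.} These vector fields obey the Leibniz rule on every monomial. Together with local energy estimates they give the rate $t^{-3/2}$ at each time frequency.
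\end{enumerate}

\subsection{Main results}

Write $r=\jp x$. We make two assumptions on $\cH$, with parameters $0<\eta\le\frac12$ and $M\ge0$.

\begin{enumerate}[leftmargin=3.2em]
\item[(AF)] (Asymptotic flatness) The coefficients $a^{jk},b^j,c$ are real, time independent and smooth on $\overline\cM$. The matrix $(a^{jk})$ is symmetric and positive definite, and for all $\alpha$
\[
|\p^\alpha(a^{jk}-\delta^{jk})|+|\p^\alpha b^j|+|\p^\alpha c|\le C_\alpha r^{-2-\eta-|\alpha|}.
\]
\item[(R)] (Polynomial resolvent bound) The Dirichlet realization of $\cH$ is nonnegative, and
\[
\|r^{-1}(\cH-z)^{-1}r^{-1}\|_{L^2\to L^2}\le C\jp z^M\qquad\text{for }z\in\mathbb C\setminus[0,\infty).
\]
\end{enumerate}
Condition (R) is a stationary counterpart of the two black-box hypotheses of \cite{OPT}: local energy decay with a loss of derivatives, and the absence of a threshold resonance.

Next come the assumptions on $\cN$. Smoothness in a complex variable always means smoothness in its real and imaginary parts.

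\begin{enumerate}[leftmargin=3.2em]
\item[(NL)] (Quadratic nonlinearity) $\cN$ is a smooth function of $x\in\overline\cM$ and $U=(u,\nabla u,\nabla^2u)$, $|U|\le1$. It is affine in $\nabla^2u$, vanishes to second order at $U=0$, and satisfies $|\p_x^\alpha\p_U^\beta\cN|\le C_{\alpha\beta}r^{-|\alpha|}$. The coefficient $q(x)$ of $|u|^2$ in its Taylor expansion at $U=0$ satisfies $|\p^\alpha q|\le C_\alpha r^{-\eta-|\alpha|}$.
\item[(E)] (Energy structure) One of the following holds.
\begin{enumerate}[leftmargin=2.6em]
\item[(E1)] For every $u$, the linearization of $\cN$ has the form
\[
\cN'(u)v=-\p_j(A^{jk}\p_kv)+iB^j\p_jv+\underline B^j\p_j\bar v+Cv+\underline C\bar v,
\]
with $A^{jk}$ real symmetric and $B^j$ real.
\item[(E2)] $\cN(u)$ is the sum of a function $\cN_0(x,u)$ and the gradient of a real functional $\int W(x,u,\nabla u)\,dx$ with respect to $\Re\int f\bar g\,dx$. Here $\cN_0$ and $W$ vanish to second and third order respectively, and their derivatives obey the same bounds as those of $\cN$.
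\end{enumerate}
\end{enumerate}
The cubic nonlinearities of \cite[Main Theorem 3]{OPT} satisfy (E1), and so do $\bar u\,\p_j\bar u$ and $\nabla\bar u\cdot\nabla\bar u$. Condition (E2) covers Hamiltonian equations whose principal part need not be complex linear. The model \eqref{eq:model} satisfies both.

We call $u_0$ \emph{compatible} if it is the restriction of a Schwartz function and all the derivatives $\p_t^ju(0)$, $j\ge0$, computed formally from \eqref{eq:main}, vanish on $\p\cK$. Every $u_0\in C_c^\infty(\cM)$ is compatible.

\begin{maintheorem}[Global existence and scattering]\label{thm:1}
Assume \textup{(AF), (R), (NL)} and \textup{(E)}. There are an integer $m$ and $\eps_0>0$ with the following property. If $u_0$ is compatible and
\[
\eps:=\|u_0\|_{H^m}+\|r^{18}u_0\|_{L^2}\le\eps_0,
\]
then \eqref{eq:main} has a unique solution $u\in L^\infty_{\rm loc}([0,\infty);H^m(\cM))$, and the following hold.
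\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item (Uniform bounds) $\|u\|_{L^\infty H^{18}}+\|r^{-3/4}u\|_{L^2H^{18}}\ls\eps$.
\item (Decay)
\begin{equation}\label{eq:decay}
\|u(t)\|_{W^{4,\infty}}\ls\eps\jp t^{-1},\qquad\|\p_tu(t)\|_{L^\infty}\ls\eps\jp t^{-3/2},\qquad|u(t,x)|\ls\eps\jp t^{-3/4}r^{-1/2}.
\end{equation}
\item (Scattering) There are $u_+\in L^2(\cM)$ and $\gamma\in L^2(\R^3)$ such that
\[
\|u(t)-e^{-it\cH}u_+\|_{L^2}\ls\eps^2\jp t^{-1/10},\qquad\lim_{t\to\infty}\big\|u(t)-t^{-3/2}e^{i|x|^2/4t}\gamma(x/t)\big\|_{L^2}=0.
\]
\end{enumerate}
\end{maintheorem}

In the cubic problem the solution decays uniformly like $t^{-3/2}$ \cite{OPT}. This is false for quadratic equations, even Hamiltonian ones.

\begin{maintheorem}[The rate $t^{-1}$ is optimal]\label{thm:2}
Assume \textup{(AF)} and \textup{(R)}, and let $\cN(u)=\frac12|\nabla u|^2-\Div(\Re u\,\nabla u)$. If $\eps_0$ is small enough, then every nonzero solution given by Main Theorem~\ref{thm:1} satisfies
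\[
\limsup_{t\to\infty}\,t\,\|u(t)\|_{L^\infty}>0.
\]
\end{maintheorem}

\begin{remark}
We describe the scope of these results.
\begin{enumerate}[leftmargin=*]
\item No null condition is imposed on terms that contain a derivative. For instance, $|\nabla u|^2$ may appear together with $u^2$ and $\bar u^2$. The first term creates a tail of size $|x|^{-2}$, which is scale critical for the other two.
\item We make no claim when $q$ does not decay. For $\cH=-\Delta$ and $\cN=|u|^2$, almost global existence is proved in \cite{GH}.
\item Our linear hypotheses are narrower than those of \cite{OPT} in two respects. The operator is stationary and self-adjoint, and $a^{jk}-\delta^{jk}$ and $b^j$ have to decay as fast as $c$. Also, our asymptotic formula holds in $L^2$ rather than uniformly.
\item Condition (E) is used only for the energy estimate and the local theory in Section~\ref{sec:energy}. We have not tried to lower $m$ or the exponent $18$.
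\end{enumerate}
\end{remark}

\begin{example}[Obstacles]
Suppose that $\cH\ge0$ equals $-\Delta$ outside a ball. Then (R) follows from the same bound with compactly supported cutoffs in place of $r^{-1}$. To see this, let $\zeta$ vanish near the ball and equal $1$ near infinity, and write $R=(\cH-z)^{-1}$ and $R_\circ=(-\Delta-z)^{-1}$. Then
\[
R\zeta=\zeta R_\circ+R[\Delta,\zeta]R_\circ .
\]
Use this identity and its adjoint, together with $\|r^{-1}R_\circ r^{-1}\|_{L^2\to H^1}\ls\jp z^{1/2}$ (see \eqref{eq:flatres}). For $\cH=-\Delta$ the cutoff bound is known for non-trapping obstacles \cite{BGT}. It is also known for unions of strictly convex obstacles that satisfy Ikawa's conditions \cite{Ika,Bur}, in particular for any two disjoint ones.
\end{example}

\begin{example}[Metrics and potentials]
Suppose that $\cK=\emptyset$, that (AF) holds, that the metric is non-trapping, and that $\cH$ has no eigenvalue and no zero resonance. Then (R) is a consequence of the global smoothing estimates of \cite{MMT}. For polynomial resolvent bounds in the presence of normally hyperbolic trapping, see \cite{WZ,DV}.
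\end{example}

\subsection{Main ideas}

Let $\omega$ be the spectral variable of $i\p_t$, and let $u_\la$ be the part of $u$ with $|\omega|\simeq\la^2$. For a free wave this is the part with spatial frequency $\la$. For $\la\le1$ we propagate the bound
\[
\|u_\la\|_{L^\infty L^2}\ls\eps\la^{1/2},
\]
together with the same bound for scaling and rotation derivatives of $u$. The exponent $\frac12$ is critical for $u^2$. It is also the best exponent compatible with $|\nabla u|^2$.

\subsubsection{The low-frequency gain}
By (R), a source term may be measured in $L^1L^2+r^{-1}L^2L^2$. Bernstein's inequality in time then shows that the part of a source $F$ at frequency $\mu$ has norm at most $\|\min(1,\mu r)F\|_{L^1L^2}$. A wave $u_\la$ lives at $r\simeq\la t$ and decays like $t^{-3/2}$. As a result the product of two such waves contributes $\mu^{1/2}$ to each frequency $\mu\ll\la$, uniformly in $\la$. Summing over $\la$ costs a logarithm, and the problem is to remove it.

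\subsubsection{The cancellations}
A derivative or a decaying coefficient gives a positive power of $\la$, which removes the logarithm. For $u^2$ we use signs. The product of two positive frequencies of size $\la^2$ has no component at frequency $\mu^2\ll\la^2$. So one factor has $\omega<0$, where $\omega-\cH$ is invertible, and that factor is as well localized as a source term. The term $\bar u^2$ is the complex conjugate. For $|u|^2$ the two frequencies do cancel, which is why (NL) restricts $q$.

\subsubsection{Pointwise decay}
Along a ray from the origin, the equation and the scaling field $2t\p_t+x\cdot\nabla$ combine into a first-order ordinary differential equation for $\p_s(su)$, where $s=|x|$. It yields $r|\nabla u_\la|\ls t^{-1/2}$. Since $t\p_t$ is elliptic of size $\la^2t$ on $u_\la$, a second use of the scaling field gives $|u_\la|\ls t^{-3/2}$. Up to a mild singularity where $r\ll1/\la$, both bounds are scale invariant.

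\subsubsection{Loss of derivatives}
Both (R) and the quasilinear terms lose derivatives. We recover them from a high Sobolev norm, which grows slowly once we know that $\|u\|_{W^{4,\infty}}\ls\eps/t$. Inside $r\le\sqrt t$ this last bound comes from an elliptic estimate modelled on the inner-scale estimate of \cite{OPT}.

\subsection{Other related works}

\subsubsection{Constant coefficients}
Global existence for $u^2$ and $\bar u^2$ in $\R^3$ is due to Hayashi--Naumkin \cite{HN}, Hayashi--Mizumachi--Naumkin \cite{HMN} and Kawahara \cite{Kaw}. Germain--Masmoudi--Shatah \cite{GMS} gave a proof by space-time resonances, and Kawamoto--Masaki--Miyazaki \cite{KMM} treated other homogeneous nonlinearities. For derivative terms and for interactions of $u\bar u$ type, see \cite{Hay,Wan,Su,GLS}.

\subsubsection{Potentials}
Germain--Hani--Walsh \cite{GHW} treated $\bar u^2$ with a large potential. L\'eger \cite{Leg21,Leg20} treated $u^2$ with small electric and magnetic potentials. Pusateri--Soffer \cite{PS} treated $u^2$ with a large, very rapidly decaying potential, through a detailed analysis of products of generalized eigenfunctions. Main Theorem~\ref{thm:1} gives global existence and scattering for the equations of \cite{GHW,PS} when the potential is smooth and decays like $r^{-2-\eta}$, although with a weaker uniform decay rate.

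\subsubsection{Origin of the tools}
Deducing space-time estimates from resolvent bounds goes back to Kato \cite{Kat}. Scaling and rotation fields were used for quadratic Schr\"odinger equations in \cite{Hay,GH}. Cutting off vector fields near an obstacle, and absorbing the errors by local energy decay, is standard for wave equations \cite{KSS,MS}. Our pointwise estimates follow ideas of Klainerman--Sideris \cite{KS} and Metcalfe--Tataru--Tohaneanu \cite{MTT}. The sign argument is a variable-coefficient substitute for Shatah's normal forms \cite{Sha}, and it is related to the modulation analysis in Bourgain's spaces \cite{Bou}.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and collects elliptic estimates. Section~\ref{sec:main} introduces the function spaces, states four propositions, and deduces Main Theorem~\ref{thm:1} from them. The propositions are proved in Sections~\ref{sec:LE}--\ref{sec:energy}. Main Theorem~\ref{thm:2} is proved in Section~\ref{sec:sharp}.

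\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We write $\|\cdot\|$ for the norm of $L^2(\cM)$ and $(f,g)=\Re\int f\bar g\,dx$. In $L^pL^q$ the time norm is taken last. The collection of spatial derivatives of $u$ of order at most $j$ is $\nabla^{\le j}u$. The letters $\la,\mu,\nu$ denote powers of $2$.

Fix $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Fix $R_0\ge1$ with $\cK\subset\{|x|<R_0/4\}$, and put $\zeta(x)=1-\chi(2|x|/R_0)$. Let $\fE$ be the class of time-independent differential operators of order at most two whose coefficients $e$ satisfy $|\p^\alpha e|\ls_\alpha r^{-2-\eta-|\alpha|}$. In particular $\cH+\Delta\in\fE$.

\subsection{Elliptic theory for $\cH$}
In this subsection all functions to which $\cH$ is applied vanish on $\p\cK$. Letting $z\uparrow0$ in (R) gives $\|r^{-1}v\|^2\ls(\cH v,v)$. Together with (AF) and Hardy's inequality, this yields
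\begin{equation}\label{eq:coercive}
\|r^{-1}v\|^2\ls\|\nabla v\|^2\simeq(\cH v,v).
\end{equation}
For real $\varphi$ we have the localization formula
\begin{equation}\label{eq:IMS}
(\cH v,\varphi^2v)=(\cH(\varphi v),\varphi v)-\int a^{jk}\p_j\varphi\,\p_k\varphi\,|v|^2\,dx.
\end{equation}
Summing the standard interior and boundary estimates over unit balls gives, for $0\le s\le1$ and $j\ge0$,
\begin{align}
\|r^{-s}v\|_{H^{j+2}}&\ls\|r^{-s}\cH v\|_{H^j}+\|r^{-s}v\|,\label{eq:ell1}\\
\|\nabla v\|_{H^{j+1}}&\ls\|\cH v\|_{H^j}+\|\nabla v\|.\label{eq:ell2}
\end{align}
For \eqref{eq:ell2}, subtract the mean of $v$ on each ball away from $\cK$ and use \eqref{eq:coercive}.

Put $[f]_\beta=\sup_y\jp y^\beta\|f\|_{L^2(\cM\cap B(y,1))}$. The next lemma is our version of the inner-scale estimate of \cite{OPT}.

\begin{lemma}\label{lem:inner}
If $w\in H^2\cap H^1_0$ is supported in $\{|x|\le R\}$ with $R\ge1$, then $[w]_0\ls R^{1/2}\|\cH w\|$.
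\end{lemma}

\begin{proof}
Let $g=\cH w$, normalized so that $R^{1/2}\|g\|=1$. Let $Nf$ be the Newtonian potential of the extension of $f$ by zero. Then $\cH(\zeta Nf)=f-Kf$, where $Kf=(1-\zeta)f+ENf$ for some $E\in\fE$. The kernel of $N$ and interior regularity give
\[
[\nabla^{\le2}Ng]_0\ls1,\qquad[\nabla^{\le2}Nf]_\beta\ls[f]_{2+\beta}\quad(0<\beta<1).
\]
Let $j$ be the least integer with $j\eta>\frac12$. By induction, $[K^ig]_{2+i\eta}\ls1$ for $1\le i\le j$. Hence $[NK^ig]_0\ls1$ for $0\le i<j$, and $\|rK^jg\|\ls1$.

By Hardy's inequality, $K$ preserves $r^{-1}L^2$ and $\zeta N$ maps this space into $\dot H^1_0(\cM)$. So $w'=w-\sum_{0\le i<j}\zeta NK^ig$ lies in $\dot H^1_0(\cM)$, and $\cH w'=K^jg$. By \eqref{eq:coercive}, $[w']_0\ls\|w'\|_{L^6}\ls\|\nabla w'\|\ls\|rK^jg\|\ls1$.
\end{proof}

\section{Proof of Main Theorem \ref{thm:1}: the main objects and the bootstrap}\label{sec:main}

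\subsection{Vector fields and time frequency}
Put $P=i\p_t-\cH$ and
\[
X=\zeta\,x\cdot\nabla,\qquad S=2t\p_t+X,\qquad\Omega_{jk}=\zeta\,(x_j\p_k-x_k\p_j).
\]
Let $Z$ stand for $S$ or one of the $\Omega_{jk}$, and let $Z^\alpha$ be a word of length $|\alpha|$ in these fields. They preserve the Dirichlet condition. By (AF), the operators $PS-(S+2)P=2\cH-[\cH,X]$ and $[P,\Omega_{jk}]$ lie in $\fE$, and $[Z,\fE]\subset\fE$. Therefore
\begin{equation}\label{eq:comm}
PZ^\alpha=\sum_{|\alpha'|\le|\alpha|}c_{\alpha'}Z^{\alpha'}P+\sum_{|\alpha'|<|\alpha|}E_{\alpha'}Z^{\alpha'},\qquad c_{\alpha'}\in\R,\quad E_{\alpha'}\in\fE.
\end{equation}

A \emph{derivative of order $l$} of $u$ is a function $\p_x^\beta Z^\alpha u$ with $|\alpha|\le16$ and $|\alpha|+|\beta|\le l$. The commutator $[Z,\p_j]$ is a combination of the $\p_k$, with smooth coefficients that are constant for $|x|\ge R_0$. So any word in $Z$ and $\p_x$ can be put in this order. If the word contains a $\p_x$, then so does every resulting term.

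We call a function $u$ on $\R\times\cM$ \emph{admissible} if it vanishes for $t\le0$ and on $\R\times\p\cK$, and if $\|v(t)\|+\|\p_tv(t)\|$ grows at most polynomially for each derivative $v$ of order $18$.

Fix a real even $\psi\in C_c^\infty(\R)$, supported in $\frac14\le|\omega|\le4$, with $\sum_\la\psi(\omega/\la^2)=1$ for $\omega\ne0$. Put $Q_\la=\psi(i\p_t/\la^2)$. Our source spaces are
\[
Y=L^1L^2+r^{-1}L^2L^2,\qquad\|F\|_\cY=\sum_{|\alpha|+|\beta|\le16}\sup_\la\,\la^{-1/2}\jp\la^L\|Q_\la\p_x^\beta Z^\alpha F\|_Y.
\]
The integer $L$ depends only on $M$ and is fixed in Section~\ref{sec:LE}. Splitting at $r=1/\mu$ and using Bernstein's inequality in time on the inner part, we get
\begin{equation}\label{eq:gain}
\|Q_\mu G\|_Y\ls\|\min(1,\mu r)G\|_{L^1L^2}.
\end{equation}
In particular, if $F$ is supported in $0\le t\le T$, then
\begin{equation}\label{eq:crudeY}
\|F\|_\cY\ls_T\|r^{17}\p_{t,x}^{\le16+L}F\|_{L^\infty L^2}.
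\end{equation}

\subsection{The four propositions}
In the first three statements $u$ is admissible and $D=\|Pu\|_\cY<\infty$.

\begin{proposition}[Linear estimates]\label{prop:lin}
If $v$ and $w$ are derivatives of $u$ of orders $18$ and $10$ respectively, then
\[
\|v\|_{L^\infty L^2}+\|r^{-3/4}v\|_{L^2L^2}\ls D,\qquad|w|\ls D\jp t^{-3/4}r^{-1/2},\qquad|\p_tw|\ls D\jp t^{-3/2}.
\]
\end{proposition}

\begin{proposition}[Uniform decay]\label{prop:unif}
If $D$ is small and $Pu=\theta(t)\cN(u)$ for $t\ge1$, with $|\theta|\le1$, then $\|u(t)\|_{W^{4,\infty}}\ls D\jp t^{-1}$.
\end{proposition}

\begin{proposition}[Nonlinear estimates]\label{prop:nonlin}
Let $D$ be small, let $T\ge2$, and let $G$ be a derivative of order $16$ of $\chi(t/T)\cN(u)$. Then, uniformly in $T$,
\[
\|\jp t^{1/10}G\|_{L^1L^2}\ls D^2,\qquad\|Q_\mu G\|_Y\ls D^2\mu^{1/2}\quad(\mu\le1).
\]
\end{proposition}

The operators $Q_\la$ are not causal. For this reason we run the bootstrap on the truncated problems
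\begin{equation}\label{eq:trunc}
Pu=\theta\,\cN(u),\qquad\theta(t)=\chi(t/T),\qquad u(0)=u_0,\qquad u|_{\p\cK}=0,
\end{equation}
with $T\ge2$ as the continuity parameter. Given $\delta_0>0$, call a solution $u\in L^\infty_{\rm loc}([0,\infty);H^m)$ of \eqref{eq:trunc} \emph{small} if $\|u(t)\|_{W^{4,\infty}}<\delta_0$ for $0\le t\le T$.

\begin{proposition}[Energy estimate and local theory]\label{prop:energy}
Let $m\ge20$ be even under \textup{(E1)} and odd under \textup{(E2)}. There is $\delta_0>0$ such that the following hold for compatible data with $\eps$ small.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item A small solution $u^T$ is unique, also on any initial time interval. With $C$ independent of $T$,
\begin{equation}\label{eq:energy}
\|u^T(t)\|_{H^m}+\jp t^{-18}\|r^{18}u^T(t)\|\le C\eps\exp\Big(C\int_0^{\min(t,T)}\|u^T\|_{W^{4,\infty}}\,dt'\Big).
\end{equation}
\item The set of $T\ge2$ for which $u^T$ exists is relatively open and contains $2$. On this set, $T\mapsto u^T$ is continuous with values in $L^\infty_{\rm loc}L^2$.
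\item The set of $T$ for which $u^T$ exists and $\|u^T(t)\|_{W^{4,\infty}}\le\delta_0/2$ on $[0,T]$ is closed.
\end{enumerate}
\end{proposition}

\subsection{The bootstrap}

\begin{proof}[Proof of Main Theorem~\ref{thm:1}]
Put $J=181L$ and $m'=2J+34$, and fix $m>18m'$ of the right parity. Interpolation on unit balls and H\"older's inequality give
\begin{equation}\label{eq:interp}
\|r^{17}v\|_{H^{j}}\ls\|r^{18}v\|^{17/18}\|v\|_{H^{18j}}^{1/18}.
\end{equation}

\smallskip\noindent\emph{Step 1: Setup.}
Suppose that $u=u^T$ exists. Let $\tilde u=(1-\chi(t))u$ for $t\ge0$ and $\tilde u=0$ for $t<0$. By \eqref{eq:energy}, \eqref{eq:interp} and the equation, $\tilde u$ is admissible. We have
\[
P\tilde u=f_0+\theta\cN(\tilde u),
\]
where $f_0$ is supported in $\frac12\le t\le1$. Put $D(T)=\|P\tilde u\|_\cY$. By \eqref{eq:crudeY}, \eqref{eq:interp} and Proposition~\ref{prop:energy}, $D(T)$ is finite and continuous in $T$. For the same reasons there is $C_1$, independent of $T$, with $\|f_0\|_\cY\le C_1\eps$ and $D(2)\le C_1\eps$.

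Let $\mathcal T$ be the set of $T\ge2$ such that $u^T$ exists and $D(T)\le2C_1\eps$.

\smallskip\noindent\emph{Step 2: High norms.}
Let $T\in\mathcal T$. Proposition~\ref{prop:unif} for $t\ge1$ and \eqref{eq:energy} for $t\le1$ give
\begin{equation}\label{eq:1/t}
\|u(t)\|_{W^{4,\infty}}\ls\eps\jp t^{-1}.
\end{equation}
For small $\eps$ the exponential in \eqref{eq:energy} is therefore $\ls\jp t$. Interpolating with \eqref{eq:1/t} and using \eqref{eq:interp}, we get
\[
\|u(t)\|_{W^{m',\infty}}\ls\eps,\qquad\|r^{17}u(t)\|_{H^{m'}}\ls\eps\jp t^{19}.
\]
Let $G$ be a derivative of order $16$ of $\theta\cN(\tilde u)$. Each $Z$ costs at most a factor $\jp t+r$, and each $\p_t$ costs two spatial derivatives. Hence
\begin{equation}\label{eq:crudeG}
\|\p_t^{\le J}G(t)\|\ls\eps^2\jp t^{35}.
\end{equation}

\smallskip\noindent\emph{Step 3: Improving the bound on $D(T)$.}
For $\mu\le1$, Proposition~\ref{prop:nonlin} gives $\|Q_\mu G\|_Y\ls\eps^2\mu^{1/2}$. For $\mu>1$, put $T_1=\mu^{10L}$. Apply \eqref{eq:crudeG} to $\chi(t/T_1)G$ and the first bound of Proposition~\ref{prop:nonlin} to the rest of $G$:
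\[
\|Q_\mu G\|_{L^1L^2}\ls\eps^2\big(\mu^{-2J}T_1^{36}+T_1^{-1/10}\big)\ls\eps^2\mu^{-L}.
\]
So $D(T)\le C_1\eps+C\eps^2\le\frac32C_1\eps$. By Proposition~\ref{prop:energy}(b), $\mathcal T$ is open. By \eqref{eq:1/t} and Proposition~\ref{prop:energy}(c), it is closed. Hence $\mathcal T=[2,\infty)$.

\smallskip\noindent\emph{Step 4: Conclusion.}
By uniqueness, the functions $u^T|_{[0,T/2]}$ fit together into the unique global solution $u$ of \eqref{eq:main}. The bounds in Propositions~\ref{prop:lin}--\ref{prop:nonlin} are uniform in $T$. They give parts 1 and 2 of the theorem, as well as $\|\jp t^{1/10}\cN(u)\|_{L^1L^2}\ls\eps^2$. The latter yields $u_+$ by Duhamel's formula.

Finally, $(i\p_t+\Delta)(\zeta u)=\zeta\cN(u)+Eu$ with $E\in\fE$, and the right side lies in $Y$. By the free smoothing estimate $\|r^{-1}e^{it\Delta}h\|_{L^2L^2}\ls\|h\|$ \cite{KY} and duality, $e^{-it\Delta}\zeta u(t)$ converges in $L^2(\R^3)$. Also $(1-\zeta)u(t)\to0$ by \eqref{eq:decay}. So there is $h_+\in L^2(\R^3)$ with
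\begin{equation}\label{eq:freescat}
\|u(t)-e^{it\Delta}h_+\|\to0.
\end{equation}
The Fraunhofer formula for $e^{it\Delta}h_+$ now gives $\gamma$.
\end{proof}

\section{Local energy estimates at fixed time frequency}\label{sec:LE}

In Sections~\ref{sec:LE} and \ref{sec:ptwise}, $u$ is admissible, and we normalize $D=1$ except in the proof of Proposition~\ref{prop:unif}.

\subsection{The forward solution operator}

\begin{lemma}\label{lem:forward}
Let $v=\phi(i\p_t/\la^2)v_0$, where $\phi\in C_c^\infty(\R\setminus0)$. Suppose that $v_0$ vanishes for $t\le0$ and that $\|v_0\|_{H^2}+\|\p_tv_0\|$ grows at most polynomially.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item If $v_0=0$ on $\p\cK$, then $\|v\|_{L^\infty L^2}+\|r^{-1}v\|_{L^2L^2}\ls\jp\la^{2M}\|Pv\|_Y$.
\item If $v_0$ is defined on $\R\times\R^3$, then $\|r^{-3/4}v\|_{L^2L^2}\ls\la^{-1/4}\|(i\p_t+\Delta)v\|_Y$.
\end{enumerate}
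\end{lemma}

\begin{proof}
(a) Choose a real $\tilde\phi\in C_c^\infty(\R\setminus0)$ with $\tilde\phi\phi=\phi$. For small $\delta>0$ let
\[
R^\pm=\tilde\phi(i\p_t/\la^2)(P\pm i\delta)^{-1}.
\]
Since $Pv$ decays rapidly as $t\to-\infty$, Duhamel's formula shows that $R^+Pv(t)\to v(t)$ in $L^2$ for each $t$ as $\delta\to0$. So it suffices to bound $R^+$ uniformly in $\delta$.

Unitarity gives the bound $L^1L^2\to L^\infty L^2$. Plancherel's theorem and (R) give
\[
\|r^{-1}R^\pm g\|_{L^2L^2}\ls\jp\la^{2M}\|rg\|_{L^2L^2}.
\]
Integrating the mass identity from $t=\mp\infty$, we get
\[
\|R^\pm g\|_{L^\infty L^2}^2\ls\|rg\|_{L^2L^2}\|r^{-1}R^\pm g\|_{L^2L^2}\ls\jp\la^{2M}\|rg\|_{L^2L^2}^2.
\]
Since $(R^-)^*=R^+$, the remaining bound $L^1L^2\to rL^2L^2$ follows by duality.

(b) By the limiting absorption principle \cite{Agm}, $r^{-3/4}(-\Delta-z)^{-1}r^{-3/4}$ is bounded from $H^{-1}$ to $H^1$, uniformly for $|z|=1$, $z\neq1$. Hardy's inequality and scaling then give
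\begin{equation}\label{eq:flatres}
\big\||x|^{-s}(-\Delta-z)^{-1}|x|^{-s'}\big\|_{L^2\to L^2}\ls|z|^{(s+s'-2)/2},\qquad s,s'\in\{\tfrac34,1\}.
\end{equation}
Now argue as in (a). The case $(s,s')=(\frac34,1)$ handles sources in $r^{-1}L^2L^2$. The case $s=s'=\frac34$, the mass identity and duality handle sources in $L^1L^2$.
\end{proof}

\subsection{Blocks}
A \emph{block of order $l$} at frequency $\la$ is a function $\phi(i\p_t/\la^2)v$, where $v$ is a derivative of order $l$ of $u$ and $\phi\in C_c^\infty(\R\setminus0)$. Constants may depend on $\phi$, and only finitely many $\phi$ will occur. If $w$ is a block, then $\la^{-2}\p_tw$ and $\la^2\p_t^{-1}w$ are blocks of the same order. Also $\p_jw$ and $Zw$ are combinations of blocks of the next order, because $[t\p_t,\phi(i\p_t/\la^2)]$ is a multiplier of the same type.

We state Lemmas~\ref{lem:blocks} and \ref{lem:ptwise} for $\la\le1$. For $\la>1$ the source has size $\la^{1/2-L}$, and each of the finitely many steps in the proofs costs at most a fixed power of $\la$. The same proofs then give the bounds stated for $\la=1$, multiplied by $\la^{C(M)-L}$. \emph{We fix an integer $L\ge C(M)+3$.} With this choice the blocks with $\la>1$, and their first time derivatives, can be summed.

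If $g\in Y$ has time frequency $\ls\la^2\le1$, then by Bernstein's inequality $g=g_1+g_2$ with
\begin{equation}\label{eq:bern}
\la^{-2}\|g_1\|_{L^\infty L^2}+\la^{-1}\|rg_2\|_{L^\infty L^2}+\|g\|_{L^2L^2}\ls\|g\|_Y.
\end{equation}

\begin{lemma}\label{lem:blocks}
Let $\la\le1$ and let $v$ be a block of order $18$. Then
\begin{equation}\label{eq:B1}
\|v\|_{L^\infty L^2}+\|r^{-1}v\|_{L^2L^2}\ls\la^{1/2},\qquad\|r^{-3/4}v\|_{L^2L^2}\ls\la^{1/4}.
\end{equation}
If $v$ contains at least one $\p_x$, then
\begin{equation}\label{eq:B2}
\|v\|_{L^\infty L^2}\ls\la^{3/2}.
\end{equation}
If $v$ has order $16$, then
\begin{equation}\label{eq:B3}
\|Pv\|_Y+\|(i\p_t+\Delta)v\|_Y\ls\la^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v=\phi(i\p_t/\la^2)Z^\alpha u$, $g=Pv$ and $j=16-|\alpha|$. We prove the bounds for $\nabla^{\le j+2}v$ by induction on $|\alpha|$.

The operators in $\fE$ commute with time-frequency multipliers, and their coefficients are $O(r^{-2})$. So \eqref{eq:comm} and the induction hypothesis give
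\[
\|\nabla^{\le j}g\|_Y\ls\la^{1/2}.
\]
Lemma~\ref{lem:forward}(a) gives the first bound in \eqref{eq:B1} for $v$. Now $\cH v=i\p_tv-g$, and $\p_tv$ is $\la^2$ times a block of the same kind. So \eqref{eq:ell1} and \eqref{eq:bern}, applied repeatedly, give $\|r^{-1}v\|_{L^2H^{j+2}}\ls\la^{1/2}$. Since $\cH+\Delta\in\fE$, this proves \eqref{eq:B3} for $\nabla^{\le j}v$.

It also shows that $\|(i\p_t+\Delta)(\zeta v)\|_Y\ls\la^{1/2}$. Lemma~\ref{lem:forward}(b) then bounds $r^{-3/4}v$, and \eqref{eq:ell1} with $s=\frac34$ extends this bound to $\nabla^{\le j+2}v$.

Finally, Bernstein's inequality gives $\|r^{-1}v\|_{L^\infty L^2}\ls\la^{3/2}$. By \eqref{eq:coercive} and \eqref{eq:bern}, at each time
\[
\|\nabla v\|^2\ls\big(\|\p_tv\|+\|g_1\|\big)\|v\|+\|rg_2\|\,\|r^{-1}v\|\ls\la^3.
\]
Since $\|g\|_{L^\infty H^j}\ls\la^{3/2}$, repeated use of \eqref{eq:ell2} gives $\|\nabla v\|_{L^\infty H^{j+1}}\ls\la^{3/2}$.
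\end{proof}

\subsection{Negative frequencies}

\begin{lemma}\label{lem:neg}
Let $\la\le1$, $|\alpha|\le16$, and $v=\phi(i\p_t/\la^2)Z^\alpha u$ with $\phi$ supported in $\{\omega<0\}$. Then
\[
\la^2\|v\|_Y+\la\|\nabla v\|_Y\ls\la^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:B3}, $g=Pv$ satisfies $\|g\|_Y\ls\la^{1/2}$. Since $\cH\ge0$, $v$ is obtained from $g$ by the operator-valued multiplier $\tilde\phi(\omega/\la^2)(\omega-\cH)^{-1}$, with $\tilde\phi\in C_c^\infty((-\infty,0))$. Its $j$-th derivative in $\omega$ has norm $\ls\la^{-2-2j}$ on $L^2$, and norm $\ls\la^{-1-2j}$ from $L^2$ to $\dot H^1$. So its kernel is integrable in time, with norms $\ls\la^{-2}$ and $\ls\la^{-1}$ respectively. This handles the part of $g$ in $L^1L^2$.

For the other part we use Plancherel's theorem. Let $(\cH+|\omega|)h=f$ with $|\omega|\simeq\la^2$. Pairing with $h$ and using \eqref{eq:coercive} gives $\la\|h\|\ls\|rf\|$. Next use \eqref{eq:IMS} with bounded approximations of $\varphi=r$:
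\[
\|\nabla(rh)\|^2+\la^2\|rh\|^2\ls\|rf\|\,\|rh\|+\|h\|^2.
\]
Hence $\la^2\|rh\|+\la\|r\nabla h\|\ls\|rf\|$.
\end{proof}

\section{Pointwise decay}\label{sec:ptwise}

At frequency $\la$ we use the rescaled variables
\[
\tau=1+\la^2|t|,\qquad\rho=\la r.
\]

\subsection{Decay of blocks}

\begin{lemma}\label{lem:ptwise}
Let $\la\le1$ and let $w$ be a block of order $10$. Then
\begin{align}
|w|+r|\nabla w|&\ls\la^2\tau^{-1/2}(1+\rho^{-1/2}),\label{eq:P1}\\
|w|&\ls\la^2\tau^{-3/2}(1+\rho^{-1/2}),\label{eq:P2}\\
\rho|w|&\ls\la^2\tau^{-1/2}.\label{eq:P3}
\end{align}
\end{lemma}

\begin{proof}
Put $\sigma=\la^{-2}+|t|$. The right side of \eqref{eq:P1} equals $\sigma^{-1/2}(\la+\la^{1/2}r^{-1/2})$. In Steps 1--3 we allow $w$ to have order $11$.

\smallskip\noindent\emph{Step 1: The region $|x|\le R_0$.}
We have $2t\p_tw=Sw-Xw$, and $\la^{-2}\p_tw$ is a block. So by \eqref{eq:B1}, both $w$ and $\sigma\p_tw$ have norm $\ls\la^{1/2}$ in $L^2_tH^3(|x|\le R_0)$. Sobolev's inequality on a time interval of length $\sigma$ gives
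\begin{equation}\label{eq:near}
|w|+|\nabla w|\ls\la^{1/2}\sigma^{-1/2}\qquad\text{for }|x|\le R_0.
\end{equation}

\smallskip\noindent\emph{Step 2: The equation along a ray.}
From now on $|x|\ge R_0$, so that $\zeta=1$. Put
\[
g=(i\p_t+\Delta)w-|x|^{-2}\Delta_{\mathbb S^2}w.
\]
Fix $y\in\mathbb S^2$, and let $\mathsf w(t,s)=s\,w(t,sy)$ and $\mathsf g(t,s)=s\,g(t,sy)$. Then $i\p_t\mathsf w+\p_s^2\mathsf w=\mathsf g$. We claim that for $s\ge R_0$ and $\ell>0$,
\begin{equation}\label{eq:source}
\int_s^{s+\ell}|\mathsf g(t,s')|\,ds'\ls\la^{1/2}\sigma^{-1/2}\big(s^{-1/2}+\ell^{1/2}\sigma^{-1/2}\big).
\end{equation}

Let $h=\Omega^\gamma g$ with $|\gamma|\le2$. Both $h$ and $(S+2)h$ are given by the formula for $g$, with $w$ replaced by blocks of order $14$. By \eqref{eq:B1} and \eqref{eq:B3}, their norms in $Y$ on $\{|x|\ge R_0\}$ are $\ls\la^{1/2}$. This implies
\begin{equation}\label{eq:fixedtime}
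\|\min(\sigma^{1/2},r)\,h(t)\|_{L^2(|x|\ge R_0)}\ls\la^{1/2}\sigma^{-1/2}.
\end{equation}
Indeed, for $|t|\le\la^{-2}$ this is \eqref{eq:bern}. For $|t|\ge\la^{-2}$, integrate along the orbits of $S$:
\[
|h(t,x)|\ls\int_1^2(|h|+|Sh|)(\vartheta^2t,\vartheta x)\,d\vartheta.
\]
Then use that the integral of $\|\min(\sigma^{1/2},r)f(t')\|$ over a time interval of length $\ls\sigma$ is $\ls\sigma^{1/2}\|f\|_Y$.

By \eqref{eq:fixedtime} and Sobolev's inequality on $\mathbb S^2$, we have $\|\min(\sigma^{1/2},s)\mathsf g\|_{L^2(ds)}\ls\la^{1/2}\sigma^{-1/2}$. The Cauchy--Schwarz inequality now gives \eqref{eq:source}.

\smallskip\noindent\emph{Step 3: Proof of \eqref{eq:P1}.}
Let $p=\p_s\mathsf w=w+s\p_sw$. By Lemma~\ref{lem:blocks}, Bernstein's inequality and Sobolev's inequality on $\mathbb S^2$,
\[
\|p\|_{L^2(ds)}\ls\sum_{|\gamma|\le2}\big(\|r^{-1}\Omega^\gamma w\|+\|\nabla\Omega^\gamma w\|\big)\ls\la^{3/2}.
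\]
Since $2t\p_t\mathsf w+sp=s(S+1)w$, we have
\[
\p_sp=\mathsf g-i\p_t\mathsf w=\frac{is}{2t}\,p+\mathsf g-\frac{is}{2t}(S+1)w.
\]
The term $\frac{is}{2t}p$ does not affect $|p|$. Use the first expression for $|t|\le\la^{-2}$ and the second for $|t|\ge\la^{-2}$. In both cases
\[
\big|\p_s|p|\big|\le|\mathsf g|+\mathsf h,\qquad\|\mathsf h\|_{L^2(ds)}\ls\la^{1/2}\sigma^{-1}.
\]
Average over $[s,s+\ell]$ with $\ell=\la\sigma$, and use \eqref{eq:source}:
\begin{equation}\label{eq:p}
|p(t,s)|\le\ell^{-1/2}\|p\|_{L^2(ds)}+\ell^{1/2}\|\mathsf h\|_{L^2(ds)}+\int_s^{s+\ell}|\mathsf g|\,ds'\ls\sigma^{-1/2}\big(\la+\la^{1/2}s^{-1/2}\big).
\end{equation}
Integrating from $R_0$ and using \eqref{eq:near}, we obtain the same bound for $w=\mathsf w/s$, and hence for $s\p_sw$. Thus the bound for $|w|$ in \eqref{eq:P1} holds for blocks of order $11$. Applying it to $\Omega_{jk}w$ completes the proof of \eqref{eq:P1} for blocks of order $10$.

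\smallskip\noindent\emph{Step 4: Proof of \eqref{eq:P2}.}
Write $\la^2w=i\p_tw'$, where $w'$ is a block of order $10$. Then $\la^2|t||w|\ls|Sw'|+r|\nabla w'|$ on all of $\cM$. Both terms are bounded by the right side of \eqref{eq:P1}.

\smallskip\noindent\emph{Step 5: Proof of \eqref{eq:P3}.}
By \eqref{eq:P1} we may assume that $s\ge\max(R_0,1/\la)$. Using primes for the quantities built from $w'$, we have $\la^2\mathsf w=\mathsf g'-\p_sp'$. Integrate this over $[s,s+1/\la]$. By \eqref{eq:source} and \eqref{eq:p}, the mean of $\mathsf w$ on this interval is $O(\sigma^{-1/2})$. By \eqref{eq:p}, so is its oscillation. Hence $\rho|w|\ls\la\sigma^{-1/2}=\la^2\tau^{-1/2}$.
\end{proof}

Combining \eqref{eq:P2} and \eqref{eq:P3} gives
\begin{equation}\label{eq:P4}
\rho^a|w|\ls\la^2\tau^{a-3/2}.
\end{equation}
This holds everywhere if $\frac12\le a\le1$, and where $\rho\ge1$ if $0\le a\le1$.

\subsection{Proof of Proposition~\ref{prop:lin}}
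For a derivative $v$ of $u$, put
\[
v_\la=Q_\la v\quad(\la<1),\qquad v_1=\sum_{\la\ge1}Q_\la v.
\]
By the choice of $L$, the function $v_1$ and its first time derivative obey the bounds \eqref{eq:B1}, \eqref{eq:B2} and \eqref{eq:P1}--\eqref{eq:P3} with $\la=1$, for the orders stated there.

By \eqref{eq:B1}, the series $\sum_{\la\le1}v_\la$ converges in $L^\infty L^2$. Its difference from $v$ has time spectrum in $\{0\}$, so it is a polynomial in $t$. It also tends to $0$ as $t\to-\infty$. Hence $v=\sum_{\la\le1}v_\la$. The first bound of the proposition follows by summing \eqref{eq:B1}. By \eqref{eq:P4} and \eqref{eq:P2},
\[
r^{1/2}|w|\ls\sum_{\la\le1}\la^{3/2}\tau^{-1}\ls\jp t^{-3/4},\qquad|\p_tw|\ls\sum_{\la\le1}\la^{7/2}\tau^{-3/2}\ls\jp t^{-3/2}.\tag*{\qed}
\]

\subsection{Proof of Proposition~\ref{prop:unif}}
By Proposition~\ref{prop:lin}, it remains to consider large $t$ and $|x|\le\sqrt t/4$. The same proposition shows that $\cH u=i\p_tu-\theta\cN(u)$ is $O(Dt^{-3/2})$ in $W^{4,\infty}$. By local elliptic regularity, it therefore suffices to prove that $[\chi(|x|/\sqrt t)\,u]_0\ls D/t$.

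Write the equation as
\begin{equation}\label{eq:innereq}
\cH u=\frac i{2t}(Su-Xu)-\theta\cN(u).
\end{equation}
On $B=\{|x|\le2\sqrt t\}$, Proposition~\ref{prop:lin} gives
\[
\|u\|_{L^2(B)}+\|Su\|_{L^2(B)}\ls Dt^{-1/4},\qquad\|\cN(u)\|_{L^2(B)}\ls Dt^{-5/4}.
\]
Pair \eqref{eq:innereq} with $\varphi^2u$, where $\varphi=\chi(|x|/(2\sqrt t))$. By \eqref{eq:coercive} and \eqref{eq:IMS},
\[
\|\nabla(\varphi u)\|^2\ls D^2t^{-3/2}+Dt^{-3/4}\|\nabla(\varphi u)\|.
\]
So $\|\nabla u\|_{L^2(|x|\le\sqrt t)}\ls Dt^{-3/4}$. Returning to \eqref{eq:innereq}, we find $\|\cH(\chi(|x|/\sqrt t)u)\|\ls Dt^{-5/4}$. Lemma~\ref{lem:inner} with $R=\sqrt t$ completes the proof. \qed

\section{Nonlinear estimates}\label{sec:nonlin}

We now prove Proposition~\ref{prop:nonlin}. Write $\cN=\cN_2+\cN_3$, where $\cN_2$ is the quadratic Taylor polynomial in $U$. When $16$ vector fields are distributed over a product of components of $U$, every factor is a derivative of $u$ of order $18$, and all factors but one have order $10$. The field $S$ turns $\chi(t/T)$ into $\tilde\chi(t/T)$ with $\tilde\chi\in C_c^\infty(\R)$.

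\subsection{Cubic and higher terms}
The contribution $G_3$ of $\cN_3$ is bounded pointwise by a sum of terms $|v||w||w'|$, with $v$ of order $18$ and $w,w'$ of order $10$. By Proposition~\ref{prop:lin}, $\|rG_3(t)\|\ls D^3\jp t^{-3/2}$. In view of \eqref{eq:gain}, this gives both estimates for $G_3$.

\subsection{The basic bilinear estimate}
By homogeneity we may take $D=1$ when treating $\cN_2$. Its contribution is a sum of terms $\tilde\chi(t/T)\,e(x)\,vw$. Here $e$ is bounded, and $v$ and $w$ are derivatives of $u$ of orders $18$ and $10$, possibly conjugated. By (NL), each term is of at least one of the following types:
\begin{enumerate}[label=(\alph*)]
\item $v$ contains a $\p_x$;
\item $w$ contains a $\p_x$;
\item $|e|\ls r^{-\eta}$;
\item $vw$ or its conjugate equals $Z^\alpha u\,Z^{\alpha'}u$.
\end{enumerate}

Decompose $v=\sum_{\la'\le1}v_{\la'}$ and $w=\sum_{\la\le1}w_\la$. The variables $\tau$ and $\rho$ will refer to $\la$. By \eqref{eq:B1} and \eqref{eq:P4} with $a=\frac34$,
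\begin{equation}\label{eq:bilin}
\|\tau^{1/10}v_{\la'}w_\la\|_{L^1L^2}\le\|r^{-3/4}v_{\la'}\|_{L^2L^2}\,\|\tau^{1/10}r^{3/4}w_\la\|_{L^2L^\infty}\ls(\la\la')^{1/4}.
\end{equation}
Since $\jp t^{1/10}\ls\la^{-1/5}\tau^{1/10}$, summation over $\la$ and $\la'$ proves the first estimate of the proposition.

\subsection{Reduction to high-high interactions}
Fix $\mu\le1$. A Littlewood--Paley decomposition gives
\[
\tilde\chi(t/T)=\sum_{\nu\gtrsim T^{-1/2}}(T\nu^2)^{-1}\chi_\nu(t),\qquad\|\chi_\nu\|_{L^\infty}+\nu^2\|\chi_\nu\|_{L^1}\ls1,
\]
where $\chi_\nu$ has time frequency $|\omega|\le4\nu^2$. It suffices to prove, uniformly in $\nu$, that
\begin{equation}\label{eq:goal}
\sum_{\la,\la'\le1}\|Q_\mu(\chi_\nu\,e\,v_{\la'}w_\la)\|_Y\ls\mu^{1/2}.
\end{equation}
Put $\Lambda=\max(\mu,\nu)$. By the frequency supports, a term vanishes unless $\la,\la'\ls\Lambda$ or $\la\simeq\la'\gg\Lambda$.

Consider the terms with $\la,\la'\ls\Lambda$. If $\nu\le\mu$, their sum is $\ls\mu^{1/2}$ by \eqref{eq:bilin}. If $\nu>\mu$, then \eqref{eq:gain}, \eqref{eq:B1} and \eqref{eq:P3} bound it by
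\[
\mu\|\chi_\nu\|_{L^1}\sum_{\la,\la'\ls\nu}\|v_{\la'}\|_{L^\infty L^2}\|rw_\la\|_{L^\infty L^\infty}\ls\mu\,\nu^{-2}\,\nu^{1/2}\,\nu\le\mu^{1/2}.
\]

For the terms with $\la\simeq\la'\gg\Lambda$, put $\kappa=\mu/\la\le1$. We shall prove
\begin{equation}\label{eq:hh}
\|Q_\mu(\chi_\nu\,e\,v_{\la'}w_\la)\|_Y\ls\mu^{1/2}\big(\la^\eta+\kappa^{1/4}\big).
\end{equation}
This is summable over $\mu\le\la\le1$, so it implies \eqref{eq:goal}.

\subsection{High-high interactions}
We use \eqref{eq:gain} and discard the bounded factor $\chi_\nu$. In the region $\rho\le1$, \eqref{eq:P2} gives
\begin{equation}\label{eq:rhosmall}
\|\min(1,\mu r)\,v_{\la'}w_\la\|_{L^1L^2(\rho\le1)}\ls\la^{1/2}\kappa\int\la^2\tau^{-3/2}\,dt\ls\mu^{1/2}\kappa^{1/2}.
\end{equation}
It remains to treat $\rho\ge1$. There \eqref{eq:P2} and \eqref{eq:P3} give
\begin{equation}\label{eq:generic}
\|\min(1,\mu r)\,w_\la\|_{L^1L^\infty(\rho\ge1)}\ls\int_1^\infty\min(\tau^{-3/2},\kappa\tau^{-1/2})\,d\tau\ls\kappa^{1/2}.
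\end{equation}
With \eqref{eq:B1}, this bounds the left side of \eqref{eq:hh} by $\mu^{1/2}$. That proves \eqref{eq:hh} for $\la\simeq1$, so we may assume that $\la\ll1/R_0$.

\smallskip\noindent\emph{Type (a).}
Use \eqref{eq:generic} together with \eqref{eq:B2} in place of \eqref{eq:B1}. The result is $\la\mu^{1/2}$.

\smallskip\noindent\emph{Type (b).}
Here $w_\la$ is a spatial derivative of a block of order $9$, so \eqref{eq:P1} gives $r|w_\la|\ls\la^2\tau^{-1/2}$ for $\rho\ge1$. Hence \eqref{eq:generic} holds with $\mu$ in place of $\kappa$. The result is $\la^{1/2}\mu^{1/2}$.

\smallskip\noindent\emph{Type (c).}
We have $r^{-\eta}\min(1,\mu r)\le\mu^{1/2}\la^{\eta-1/2}\rho^{1/2-\eta}$. By \eqref{eq:P4},
\[
\|\rho^{1/2-\eta}w_\la\|_{L^1L^\infty(\rho\ge1)}\ls\int_1^\infty\tau^{-1-\eta}\,d\tau\ls1.
\]
With \eqref{eq:B1}, the result is $\la^\eta\mu^{1/2}$.

\smallskip\noindent\emph{Type (d).}
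Since $Q_\mu$ commutes with complex conjugation, we may assume that $v=Z^\alpha u$ and $w=Z^{\alpha'}u$. Split $v_{\la'}=v^++v^-$ and $w_\la=w^++w^-$ according to the sign of $\omega$. All four functions are blocks. The product $\chi_\nu e\,v^+w^+$ has time frequency $\omega\gtrsim\la^2\gg\mu^2$, so $Q_\mu$ annihilates it. What remains is
\[
v^-w_\la+v^+w^-.
\]
In $\rho\le1$ both products obey \eqref{eq:rhosmall}. For dyadic $R\ge1/\la$, let $A_R=\{R\le r\le2R\}$. We claim that
\begin{equation}\label{eq:null}
\|v^-w_\la\|_{L^1L^2(A_R)}+\|v^+w^-\|_{L^1L^2(A_R)}\ls\la^{-1/2}R^{-1}.
\end{equation}

For the first product, \eqref{eq:P3} and \eqref{eq:P2} give $\|w_\la\|_{L^\infty L^\infty(A_R)}\ls\la/R$ and $\|w_\la\|_{L^2L^\infty(A_R)}\ls\la$. By Lemma~\ref{lem:neg},
\[
\|v^-w_\la\|_{L^1L^2(A_R)}\ls\|v^-\|_Y\big(\|w_\la\|_{L^\infty L^\infty(A_R)}+R^{-1}\|w_\la\|_{L^2L^\infty(A_R)}\big)\ls\la^{-3/2}\,\frac\la R.
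\]

For the second product, apply Sobolev's inequality on $\mathbb S^2$ and on radial intervals of length $1/\la$. With $\tilde A_R$ a slightly larger annulus,
\[
\|w^-\|_{L^\infty(A_R)}\ls R^{-1}\sum_{|\gamma|\le2}\big(\la^{1/2}\|\Omega^\gamma w^-\|_{L^2(\tilde A_R)}+\la^{-1/2}\|\nabla\Omega^\gamma w^-\|_{L^2(\tilde A_R)}\big).
\]
For any $h$, we have by \eqref{eq:B1}
\[
\int\|v^+\|_{L^2(A_R)}\|h\|_{L^2(\tilde A_R)}\,dt\ls\big(\|v^+\|_{L^\infty L^2}+\|r^{-1}v^+\|_{L^2L^2}\big)\|h\|_Y\ls\la^{1/2}\|h\|_Y.
\]
Lemma~\ref{lem:neg} applies to $\Omega^\gamma w^-$. It gives
\[
\|v^+w^-\|_{L^1L^2(A_R)}\ls R^{-1}\la^{1/2}\big(\la^{1/2}\la^{-3/2}+\la^{-1/2}\la^{-1/2}\big)\ls\la^{-1/2}R^{-1}.
\]
This proves \eqref{eq:null}. Summing over $R$,
\[
\sum_{R\ge1/\la}\min(1,\mu R)\,\la^{-1/2}R^{-1}\ls\la^{1/2}\kappa\,(1+|\log\kappa|)\ls\mu^{1/2}\kappa^{1/4}.
\]
This completes the proof of \eqref{eq:hh}, and of Proposition~\ref{prop:nonlin}. \qed

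\section{Energy estimates and local theory}\label{sec:energy}

We prove Proposition~\ref{prop:energy}. As in \cite{OPT}, we commute only with $\p_t$, which preserves the boundary condition. Write $m=2n$ under (E1) and $m=2n+1$ under (E2).

\smallskip\noindent\emph{Step 1: Regularization.}
By Borel's lemma there is a Schwartz function $u_a(t,x)$ whose Taylor series at $t=0$ is the formal solution of \eqref{eq:main}. For small $\delta>0$, consider
\begin{equation}\label{eq:reg}
(i-\delta)\p_tu=\cH u+\theta\cN(u)-\delta\,\p_tu_a,\qquad u(0)=u_0,\qquad u|_{\p\cK}=0.
\end{equation}
This problem has the same formal solution, so $u_0$ satisfies its compatibility conditions to all orders. As long as $\|u\|_{W^{4,\infty}}\le2\delta_0$, it is a quasilinear parabolic system with Dirichlet conditions. Indeed, its linearized principal part is symmetric and positive with respect to $(\cdot,\cdot)$, and pairing with the time derivative gives maximal regularity. By the standard theory \cite{Ama,Lun}, \eqref{eq:reg} has a smooth solution with values in $H^\infty$. This solution continues as long as the smallness persists and the $H^m$ norm stays bounded.

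In Steps 2--4, $u$ is this solution, $u_j=\p_t^ju$, and $\mathsf s=\|u(t)\|_{W^{4,\infty}}\le2\delta_0$. The last term in \eqref{eq:reg} adds errors $O(\delta)(1+\|u\|_{H^m})$ to the bounds below. They disappear as $\delta\to0$, and we do not display them.

\smallskip\noindent\emph{Step 2: Product estimates.}
Let $V=\nabla^{\le l}u$ with $2\le l\le4$. By \eqref{eq:reg}, $\p_tV$ is a sum of spatial derivatives of order at most two of smooth functions of $(t,x,V)$ that vanish at $V=0$. Let $\Psi_i$ be smooth functions of $(t,x,V)$ with bounded derivatives, whose orders of vanishing at $V=0$ add up to at least $d\in\{1,2\}$. Eliminating the time derivatives and applying the Gagliardo--Nirenberg inequality, we get
\begin{equation}\label{eq:moser}
\Big\|\prod_i\p_t^{j_i}\Psi_i\Big\|_{H^s}\ls\mathsf s^{d-1}\|V\|_{H^{s+2\sum j_i}}.
\end{equation}
With $l=2$ this gives
\[
\|u_j\|_{H^s}\ls\|u\|_{H^{s+2j}},\qquad\|\p_t^j(\theta\cN(u))\|_{H^s}\ls\mathsf s\|u\|_{H^{s+2j+2}}.
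\]
Apply \eqref{eq:ell1} with no weight to $\cH u_j=(i-\delta)u_{j+1}-\p_t^j(\theta\cN(u))$, for $j=0,\dots,n-1$. After interpolating the lower-order terms, we obtain for small $\delta_0$
\begin{equation}\label{eq:equiv}
\|u\|_{H^m}\simeq\|u\|+\|\nabla^{m-2n}u_n\|.
\end{equation}
Since $\cH\ge0$, we also have $\frac d{dt}\|u\|^2\ls\mathsf s\|u\|_{H^m}^2$.

\smallskip\noindent\emph{Step 3: The case \textup{(E1)}.}
We have
\[
(i-\delta)\p_tu_n=(\cH+\theta\cN'(u))u_n+F_n.
\]
Each term of $F_n$ is at least quadratic. It is a smooth function of $(t,x,\nabla^{\le2}u)$ times factors $\nabla^{\le2}u_{j_i}$ with $j_i\ge1$ and $\sum(j_i-1)\le n-2$. By \eqref{eq:moser} with $l=4$, $\|F_n\|\ls\mathsf s\|u\|_{H^m}$.

Divide by $i-\delta$ and pair with $u_n$. The second-order terms contribute a nonpositive multiple of $\delta$. Since $B^j$ is real, the first-order terms in $\cN'(u)$ give
\[
\Im\int iB^j\p_ju_n\,\bar u_n=\frac12\int B^j\p_j|u_n|^2,\qquad\int\underline B^j\p_j\bar u_n\,\bar u_n=\frac12\int\underline B^j\p_j(\bar u_n^2),
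\]
and we integrate these by parts. The remaining first-order term carries a factor $\delta$ and is absorbed by the dissipation. Hence $\frac d{dt}\|u_n\|^2\ls\mathsf s\|u\|_{H^m}^2$.

\smallskip\noindent\emph{Step 4: The case \textup{(E2)}.}
Put $\bd u=(u,\nabla u)$ and $\bd^*(V_0,V)=V_0-\Div V$. Then $\cN=\bd^*W'(x,\bd u)+\cN_0$, where $W'$ is the real gradient of $W$ in its second argument. The operator $\mathsf L=\cH+\theta\,\bd^*W''\bd$ is symmetric for $(\cdot,\cdot)$, and
\[
(i-\delta)\p_tu_n=\mathsf Lu_n+\theta\cN_0'(u)u_n+\bd^*\Phi.
\]
Each term of $\Phi$ and of $\p_t\Phi$ is at least quadratic. It is a smooth function of $(t,x,\bd u)$ times factors $\bd u_{j_i}$ with $j_i\ge1$ and $\sum(j_i-1)\le n-1$. By \eqref{eq:moser} with $l=3$,
\[
\|\Phi\|+\|\p_t\Phi\|\ls\mathsf s\|u\|_{H^m},\qquad\text{and so}\qquad\|\p_tu_n\|_{H^{-1}}\ls\|u\|_{H^m}.
\]
Pair the equation with $\p_tu_n$, which vanishes on $\p\cK$. Since $((i-\delta)f,f)\le0$,
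\[
\frac12\frac d{dt}\Big[(\mathsf Lu_n,u_n)+2(\Phi,\bd u_n)\Big]\le\frac12\big((\p_t\mathsf L)u_n,u_n\big)+(\p_t\Phi,\bd u_n)-\big(\theta\cN_0'(u)u_n,\p_tu_n\big).
\]
The right side is $\ls\mathsf s\|u\|_{H^m}^2$. For the last term we use that $\cN_0'(u)u_n\in H^1_0$. By \eqref{eq:coercive} and \eqref{eq:equiv}, the sum of $\|u\|^2$ and the bracket is comparable to $\|u\|_{H^m}^2$.

In both cases Gronwall's inequality gives the $H^m$ bound in \eqref{eq:energy} for \eqref{eq:reg}, on bounded time intervals and up to errors that vanish with $\delta$.

\smallskip\noindent\emph{Step 5: Differences and the limit $\delta\to0$.}
Consider two solutions with the same data, with parameters $(\delta,T')$ and $(0,T)$, on a bounded interval where both have $W^{4,\infty}$ norm at most $2\delta_0$. Their difference $v$ solves the linearized equation, with coefficients averaged along the segment between them. The source in this equation tends to $0$ in $L^\infty L^2$ as $(\delta,T')\to(0,T)$. Averaging preserves the structure used in Steps 3 and 4. The same pairings, with $v$ in place of $u_n$, show that $v\to0$ in $L^\infty L^2$. For $(\delta,T')=(0,T)$ they give uniqueness.

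Suppose that $u^T$ exists. It remains small on a slightly longer interval. Interpolation with the $H^m$ bound upgrades the convergence of $v$ to $L^\infty W^{4,\infty}$. By a continuity argument, for $(\delta,T')$ near $(0,T)$ the solution of \eqref{eq:reg} exists and is small on that interval, and it converges to $u^T$. Weak limits as $\delta\to0$ give $u^{T'}$ and the $H^m$ bound in \eqref{eq:energy}. Near and after time $T$ the equation is linear and $u^T(t)$ lies in the domain of $\cH^{m/2}$, so the bound persists for all later times.

For $T=2$ and small $\eps$, the $H^m$ bound itself keeps the solution of \eqref{eq:reg} small, and a weak limit gives $u^2$. This proves (b). Part (c) follows from the $H^m$ bound by taking a weak limit.

\smallskip\noindent\emph{Step 6: The weighted bound.}
Let $u=u^T$. On unit balls the Gagliardo--Nirenberg inequality gives
\[
\|\cN(u)\|_{L^2}\ls\|u\|_{W^{2,4}}^2\ls\|u\|_{W^{4,\infty}}\|u\|_{L^2}.
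\]
Put $y=\|r^{18}u\|$. The weighted mass identity and \eqref{eq:interp} with $j=1$ give
\[
y'\ls\theta\|u\|_{W^{4,\infty}}\,y+\|r^{17}u\|_{H^1}\ls\theta\|u\|_{W^{4,\infty}}\,y+y^{17/18}\|u\|_{H^{18}}^{1/18}.
\]
This is justified by first replacing $r$ with $r/(1+\delta r)$. Gronwall's inequality for $y^{1/18}$ gives the second bound in \eqref{eq:energy}. \qed

\section{Proof of Main Theorem \ref{thm:2}}\label{sec:sharp}

The nonlinearity satisfies (NL), and it satisfies (E2) with $W=\frac12\Re u\,|\nabla u|^2$ and $\cN_0=0$. So the energy $\frac12(\cH u,u)+\int W\,dx$ is conserved. For small $\eps$ it is comparable to $\|\nabla u\|^2$, by \eqref{eq:coercive} and \eqref{eq:decay}. Hence $\|\nabla u(t)\|\simeq\|\nabla u_0\|>0$.

Since $u$ is bounded in $H^{18}$, the convergence in \eqref{eq:freescat} also holds in $H^1$. By the Fraunhofer formula,
\[
|\nabla u(t,x)|^2=t^{-3}g(x/t)+o_{L^1}(1),\qquad0\le g\in L^1(\R^3),\quad g\ne0.
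\]
Choose $0\le\varphi\in C_c^\infty(\R^3\setminus0)$ such that $c_0=\int_1^2\!\int\varphi(s\xi)g(\xi)\,d\xi\,ds>0$, and put $\varphi_R(x)=\varphi(x/R)$. As $R\to\infty$,
\begin{equation}\label{eq:lower}
\int_0^{R^2}\!\!\int\varphi_R|\nabla u|^2\,dx\,dt\ge\int_R^{2R}\!\!\int\varphi_R|\nabla u|^2\,dx\,dt=c_0R+o(R).
\end{equation}

On the other hand, testing the equation against $\varphi_R$ gives
\[
\frac12\int_0^{R^2}\!\!\int\varphi_R|\nabla u|^2=i\Big[\int u\,\varphi_R\,dx\Big]_0^{R^2}-\int_0^{R^2}\!\!\int u\,\overline{\cH\varphi_R}-\int_0^{R^2}\!\!\int\Re u\,\nabla u\cdot\nabla\varphi_R.
\]
Suppose that $t\|u(t)\|_{L^\infty}\to0$. We show that each term on the right is $o(R)$.

The first term is at most $CR^3\|u(R^2)\|_{L^\infty}+\|u_0\|_{L^1}\|\varphi\|_{L^\infty}=o(R)$.

For the second term, note that $|\cH\varphi_R|\ls R^{-2}$. Fix $0<\vartheta<1$. Use the last bound in \eqref{eq:decay} for $t\le\vartheta R^2$, and the hypothesis for $t\ge\vartheta R^2$. This bounds the term by
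\[
CR\int_0^{R^2}\|u(t)\|_{L^\infty(r\simeq R)}\,dt\ls R\big(\vartheta^{1/4}+o(1)\,|\log\vartheta|\big).
\]
Since $\vartheta$ is arbitrary, it is $o(R)$.

The third term is $\ls R^{1/2}\|r^{-3/4}u\|_{L^2H^1}^2\ls R^{1/2}$, by part 1 of Main Theorem~\ref{thm:1}.

This contradicts \eqref{eq:lower}. \qed

\end{document}
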